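# Viscous conservation laws with rough additive noise: global solutions and exponential ergodicity beyond quadratic flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\partial_tu+\partial_xA(u)=\nu\partial_x^2u+\xi$ on the circle, with $\xi$ mean-zero space-time white noise, is globally well posed for every polynomial $A$. When $\deg A\ge2$, the law of the solution converges exponentially fast in total variation, uniformly over mean-zero initial data. Well-posedness and exponential synchronisation hold more generally for $C^1$ fluxes that are convex or concave near each of $\pm\infty$ and have polynomially growing derivative. The only requirement on the additive Wiener noise is that the linear equation have continuous solutions. For function-valued noise we obtain well-posedness and exponential synchronisation in every dimension and for every locally Lipschitz flux, with no growth condition.

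## 1. Introduction

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, consider
$$du+\operatorname{div}A(u)\,dt=\nu\Delta u\,dt+\sum_{k\ge1}g_k\,dW^k. \tag{1}$$
The $W^k$ are independent Brownian motions, and the $g_k\in L^2$ have mean zero. After a time change we take $\nu=1$.

### Previous results

*Regular noise.* Martel and Reygner [MR] proved well-posedness, and existence and uniqueness of an invariant measure, without a convergence rate. They assume that $d=1$, $\sum\|g_k\|_{H^2}^2<\infty$, $A''$ is locally Lipschitz and $A'$ grows polynomially. Peng and Su [PS] proved unique ergodicity in any dimension for polynomial fluxes and finitely many forced Fourier modes, under a Hörmander-type condition.

Boritchev [B] obtained an algebraic rate, uniform in $\nu$, for strongly convex fluxes. On the circle, Djurdjevac and Shirikyan [DS] proved exponential stability under bounded forcing and almost sure synchronisation under random forcing. Djurdjevac and Rosati [DR] proved exponential synchronisation with Dirichlet conditions, for finitely many Hölder noise modes and coercive or polynomially growing fluxes.

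*Rough noise.* With space-time white noise, global solutions are known for Burgers' equation [DDT] and for fluxes of at most quadratic growth [G]. The theory for higher polynomial growth [GR] requires spatially correlated noise. Recent work on rougher noise, such as [DJP, J], concerns the Burgers flux.

The obstruction is that the cancellation $\int |u|^{m-2}u\,\partial_xA(u)=0$ is exploited through Itô's formula, whose correction term is infinite for white noise. The introduction of [DR] leaves open global well-posedness and coming down from infinity for conservation laws with irregular noise and no Cole–Hopf transform.

### Results

Write $\|\cdot\|$ for the supremum norm in $x$ and $\|\cdot\|_m$ for the $L^m$ norm. Let $\mathcal X$ be the space of continuous mean-zero functions. Set $S_t=e^{t\Delta}$ and
$$z(t)=\sum_k\int_0^tS_{t-s}g_k\,dW^k_s,\qquad \mathcal DJ(t)=\int_0^t\operatorname{div}S_{t-s}J(s)\,ds.$$
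A *solution* is an adapted process, continuous in $(t,x)$, satisfying
$$u(t)=S_tu_0-\mathcal D[A(u)](t)+z(t).$$
We use the following hypotheses.

**(N)** The series defining $z(t)$ converges in $L^2(\Omega;L^2)$, and $z$ has a modification continuous in $(t,x)$.

**(F)** $A\in C^1(\mathbb R)$ and $|A'(u)|\le C(1+|u|)^p$ for some $p\ge1$. For some $\kappa\in[0,1)$, on each of the half-lines $\pm u\ge0$, the function $A'$ is a monotone function plus $O((1+|u|)^\kappa)$.

Condition (N) is necessary for a solution to exist. It holds for space-time white noise $\xi$ and for $(-\Delta)^\alpha\xi$ with $\alpha<1/4$. The directions of monotonicity in (F) are arbitrary, so every polynomial satisfies (F) with $\kappa=0$.

**Theorem 1.** *Assume one of the following.*

* **(R)** *$d=1$, and (N) and (F) hold.*
* **(T)** *$d\ge1$, $A:\mathbb R\to\mathbb R^d$ is locally Lipschitz, and $G=\sum g_k^2\in L^q$ for some $q\in[1,\infty)$ with $q>d/2$.*

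*Then:*

**(a)** *Every $u_0\in\mathcal X$ gives a unique global solution. The solutions form a Feller process on $\mathcal X$, and for every $r\ge1$,*
$$\mathbb E\sup_{t\le s\le t+1}\|u(s)\|^r\le C_r\big(1+e^{-c_rt}\|u_0\|^r\big). \tag{2}$$
*In case (T), these constants do not depend on $A$.*

**(b)** *Two solutions with data in $\mathcal X$ and the same noise satisfy*
$$\mathbb E\|u(t)-v(t)\|_1\le Ce^{-ct}(1+\|u_0\|+\|v_0\|)\|u_0-v_0\|_1. \tag{3}$$
*If $A'$ grows polynomially, in particular in case (R), then for some $N$,*
$$\mathbb E\|u(t)-v(t)\|\le Ce^{-ct}(1+\|u_0\|+\|v_0\|)^N. \tag{4}$$

**(c)** *There is a unique invariant probability measure $\mu$ on $\mathcal X$, and $\int\|u\|^r\,d\mu\le C_r$ for all $r\ge1$.*

Taking $v_0\sim\mu$ in (3) or (4) gives exponential convergence to $\mu$ in the corresponding Wasserstein distance.

**Theorem 2.** *Assume (R).*

**(a)** *$\int\exp(\|u\|^\theta)\,d\mu<\infty$ for every $0<\theta<2(1-\kappa)$.*

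**(b)** *Suppose $g_k=\sigma_ke_k$, where $(e_k)$ is an orthonormal basis of the mean-zero subspace of $L^2$ and $\inf\sigma_k>0$. Then*
$$\|\operatorname{Law}u(t)-\mu\|_{TV}\le Ce^{-ct}(1+\|u_0\|)^N. \tag{5}$$

**(c)** *Suppose that, for large $|u|$, $A$ is $C^2$ and $|A''(u)|\ge c|u|^{\sigma-1}$ for some $\sigma>0$. This holds for every polynomial of degree at least two. Then $\sup_{u_0\in\mathcal X}\mathbb E\|u(1)\|^r<\infty$ for all $r\ge1$. Consequently, for $t\ge1$ one can take $N=0$ in (4), and also in (5) under the hypothesis of (b).*

**(d)** *Under (F), the equation on $(0,1)$ with homogeneous Dirichlet conditions and additive space-time white noise has a unique global continuous solution for every continuous initial datum vanishing at the endpoints.*

The main new result is case (R), together with Theorem 2. To my knowledge, even non-explosion under white noise was unknown for general polynomial fluxes. Case (T) includes all the equations of [MR] and [PS]. It removes the growth and Hörmander conditions and gives an exponential rate. For $d=1$ it requires only $\sum\|g_k\|_2^2<\infty$.

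Our rates depend on $\nu$. For rough noise we do not treat strongly oscillating fluxes, such as $A'(u)=u\sin u$, or multiplicative noise, so our results do not contain all of [G].

### Method

We show that, with high probability, solutions started from suitable large constants stay relatively close to those constants. These solutions serve as barriers. Their construction adapts the doubling-of-variables gradient estimate of Kruzhkov and Ishii–Lions, and Oleinik's semiconcavity estimate. An interaction functional of Glimm–Bony type then shows that large solutions decrease.

Once (2) is known, synchronisation follows from positivity of a fundamental solution. This idea goes back to Sinai; see [DR, DS].

## 2. Preliminaries

Standard heat kernel bounds give
$$\|\mathcal DJ(t)\|\le C\int_0^t\frac{\|J(s)\|}{\sqrt{t-s}}\,ds,\qquad \|\mathcal DJ\|_{C^{1/4}([0,T]\times\mathbb T^d)}\le C_T\sup_{t\le T}\|J(t)\|. \tag{6}$$
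Assume (N). For globally Lipschitz $A$, Picard iteration gives a unique global solution for every continuous datum, and it depends continuously on $(u_0,z)$. For locally Lipschitz $A$, truncation gives a unique solution up to blow-up of $\|u\|$. Once blow-up is excluded, uniqueness and continuous dependence give the Markov and Feller properties.

The difference $w=u-v$ of two solutions with the same noise satisfies
$$\partial_tw+\operatorname{div}(bw)=\Delta w, \tag{7}$$
where $b=(A(u)-A(v))/(u-v)$, and $b=0$ where $u=v$.

**Lemma 3.** *Let $w$ be a continuous distributional solution of (7) on $\mathbb T^d$, with $b$ measurable, $|b|\le L$ and $L\ge1$.*

1. *The integral $\int w$ is constant, and $\partial_tw_\pm+\operatorname{div}(bw_\pm)\le\Delta w_\pm$. In particular $\|w_\pm(t)\|_1$ is nonincreasing, so ordered solutions of (1) remain ordered.*
2. *If $t\ge s+L^{-2}$, then $\|w_\pm(t)\|\le CL^d\|w_\pm(s)\|_1$.*
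3. *If $t\ge s+L^{-2}$ and $\int w=0$, then $\|w(t)\|_1\le(1-\eta_L)\|w(s)\|_1$, where $\eta_L>0$ depends only on $L$ and $d$.*

*Proof.* Since $bw$ is locally bounded, $w$ is locally in $L^2_tH^1_x$. Apply the chain rule to convex approximations $\Phi_n$ of the positive part, with $0\le\Phi_n''\le Cn\mathbf 1_{(0,1/n)}$. The error $\Phi_n''(w)\,w\,b\cdot\nabla w$ tends to zero in $L^1_{\rm loc}$. This proves the differential inequality, by a local argument, and part 1 follows.

By Aronson's theorem [A], when $|b|\le1$ the fundamental solution of (7) on $\mathbb R^d$ has two-sided Gaussian bounds for times at most one, with constants depending only on $d$. Rescale and periodise. Over a time $L^{-2}$, the kernel $P$ on the torus then satisfies
$$\eta_L\le P(x,y)\le CL^d,\qquad \int P(x,y)\,dx=1.$$
The upper bound and part 1 give part 2. If $\int w=0$, we may replace $P$ by $P-\eta_L\ge0$, which gives part 3. ∎

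## 3. The linear equation with a large velocity

In Sections 3–5 we assume (R) and fix $T\ge20$. Constants may depend on $T$. Sections 3 and 4 do not use that the $g_k$ have mean zero.

Write $f^*=\sup_{[0,T]\times\mathbb T}|f|$. Let $Z_\beta$ be the solution of (1) with flux $u\mapsto\beta u$ and initial datum zero.

**Lemma 4.** *For $B\ge2$, $|\beta|\le B$ and $\zeta>0$,*
$$\mathbb P(Z_\beta^*>\zeta)\le CB^{16}\exp\Big(-\frac{\zeta^2}{C\log B}\Big).$$

*Proof.* By Fernique's theorem, $z^*$ has Gaussian tails. Consider the $\ell^2$-valued function $\mathbf g_s=(S_sg_k)_k$. For almost every $x$,
$$\int_0^T|\mathbf g_r(x)|^2\,dr=\mathbb E\,z(T,x)^2\le C.$$
For $r\le s/2$, the heat kernel at time $s-r$ is at most $\sqrt2$ times the kernel at time $s$. Jensen's inequality therefore gives
$$|\mathbf g_s|^2\le S_{s-r}|\mathbf g_r|^2\le\sqrt2\,S_s|\mathbf g_r|^2.$$
Averaging over $r\in(0,s/2)$ yields $|\mathbf g_s|^2\le C/s$. Since $\mathbf g_s=S_{s/2}\mathbf g_{s/2}$, we also have $|\partial_x\mathbf g_s|\le C/s$.

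The field $y=Z_\beta-z$ is continuous, centred and Gaussian. Itô's isometry gives
$$\mathbb E\,y(t,x)^2=\int_0^t|\mathbf g_s(x-\beta s)-\mathbf g_s(x)|^2\,ds\le C\int_0^T\min(B^2,s^{-1})\,ds\le C\log B.$$
This holds for almost every $x$, and the bound extends to all $x$ by Fatou's lemma.

Next, $y_t+\beta y_x-y_{xx}=-\beta z_x$. Duhamel's formula with the translated heat kernel gives $y^*\le CBz^*$. The identity $y=-\beta\mathcal D(z+y)$ and (6) then give $\|y\|_{C^{1/4}}\le CB^2z^*$.

Take a space-time grid of mesh $B^{-8}$, with at most $CB^{16}$ points. Then
$$Z_\beta^*\le\max_{\rm grid}|y|+Cz^*.$$
A union bound finishes the proof. ∎

## 4. Barriers

Fix $0<\theta<2(1-\kappa)$, and choose $\varepsilon>0$ with $\theta<2(1-\kappa-4\varepsilon)$. Throughout, $K$ exceeds a deterministic constant $K_0$ that does not depend on the initial datum.

Let $H\in C^1$ equal $A$ on $[-2K,2K]$ and be affine on each complementary half-line. In this section, solutions are solutions with flux $H$. Put
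$$L=K^{p+1},\qquad \zeta=K^{1-\kappa-4\varepsilon}.$$
Then $|H'|\le L$.

The reflection $x\mapsto-x$ replaces $A$ by $-A$ and preserves (N). We may therefore assume that the monotone function in (F) is nondecreasing on $[0,\infty)$. With $\omega=CK^\kappa$, this gives
$$H'(y)-H'(x)\ge-\omega,\qquad \operatorname*{osc}_{[x,y]}H'\le H'(y)-H'(x)+2\omega\qquad(0\le x\le y). \tag{8}$$
The second inequality follows from the first.

### Choice of levels

Let $I\subset[0,2K]$ be a closed interval with centre $a$ and length $\ell\ge K^{1-\varepsilon}$. Define
$$\Lambda=\operatorname*{osc}_IH',\qquad \delta=\frac{\ell}{(\log K)^2},\qquad \gamma=\tfrac12\Lambda K^{-\varepsilon}.$$
We call $I$

* *flat* if $\Lambda\le K^{\kappa+2\varepsilon}$;
* *curved* if it is not flat and $H'(y)-H'(x)\ge\gamma$ whenever $x,y\in I$ and $y-x\ge\delta$.

For large $K$ we have $\zeta\le\ell/6$. Moreover,
$$2(\Lambda\zeta+1)\le\ell\quad\text{if $I$ is flat}, \tag{9}$$
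$$\gamma\ge2\omega,\qquad 4(\Lambda\zeta+1)\le\gamma\delta\quad\text{if $I$ is not flat}. \tag{10}$$
Indeed, in the first case $\Lambda\zeta\le K^{1-2\varepsilon}$. In the second, $\gamma\ge K^{\kappa+\varepsilon}/2$ and $\Lambda\zeta/\gamma\le2K^{1-3\varepsilon}$.

**Lemma 5.** *Every closed subinterval of $[0,2K]$ of length $K/20$ contains a flat or curved interval.*

*Proof.* Start with the given interval. If the current interval is not flat and has a subinterval of length $\delta$ on which $\operatorname{osc}H'\le\Lambda K^{-\varepsilon}$, replace it by that subinterval. Otherwise stop.

Initially $\Lambda\le K^{p+2}$, so there are at most $1+(p+2)/\varepsilon$ replacements. Each divides the length by $(\log K)^2$, so all lengths exceed $K^{1-\varepsilon}$.

If the final interval is not flat, then $\operatorname{osc}_{[x,y]}H'>2\gamma$ on each subinterval of length at least $\delta$. By (8) and (10), $H'(y)-H'(x)\ge2\gamma-2\omega\ge\gamma$. ∎

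Call $I$ *quiet*, for a given realisation of the noise, if $Z_\beta^*\le\zeta$ for $\beta=H'(a)$. By Lemma 4 with $B=L$, every deterministic $I$ satisfies
$$\mathbb P(I\text{ is not quiet})\le\tfrac1{10}e^{-K^\theta}. \tag{11}$$
The rest of this section is pathwise.

### The equation for the primitive

Let $I$ be quiet, and write $\beta=H'(a)$ and $Z=Z_\beta$. Let $u$ be a solution with any continuous initial datum. Then $v=u-Z$ satisfies
$$v(t)=S_tu_0-\mathcal DJ(t),\qquad J=H(v+Z)-\beta Z.$$
Wherever $|v-a|\le\ell/3$, both $v$ and $v+Z$ lie in $I$, so
$$|J-H(v)|=\Big|\int_0^Z\big(H'(v+s)-\beta\big)\,ds\Big|\le\Lambda\zeta.$$

On the real line, set
$$h_0(x)=\int_0^xu_0,\qquad h(t)=S_th_0-\int_0^tS_{t-s}J(s)\,ds.$$
Then $h_x=v$ and $h(t,x+1)-h(t,x)=\int_{\mathbb T}u_0$.

Let $h^\eta$ be a spatial mollification of $h$. It is $C^1$ in time and smooth in space. The mollifications of $v$ and $J$ converge uniformly. Hence, for all sufficiently small $\eta$,
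$$h^\eta_t+H(h^\eta_x)+F^\eta=h^\eta_{xx},\qquad |F^\eta|\le\Lambda\zeta+1\ \text{ wherever }|h^\eta_x-a|\le\ell/4. \tag{12}$$

We will use the following elementary fact. The maximum over a compact set of a family that is continuously differentiable in time is Lipschitz in time. At almost every time, its derivative equals the time derivative at a maximiser.

**Lemma 6.** *Let $I$ be flat and quiet.*

1. *If $\int u_0\le a$, then $u(t,\cdot)\le\max I$ for $\|(u_0-a)_+\|/\ell\le t\le T$.*
2. *If $u_0\equiv a$, then $u$ takes values in $I$ on $[0,T]\times\mathbb T$.*

*Proof.* Put $\psi(r)=ar+\frac\ell4r(1-r)$ and
$$M(t)=\max_{x\in\mathbb T,\ 0\le r\le1}\big[h^\eta(t,x+r)-h^\eta(t,x)-\psi(r)\big]\ge0.$$
Then $M(0)\le\|(u_0-a)_+\|$. The bracket is nonpositive at $r=0$ and at $r=1$. Thus, if $M(t)>0$, a maximiser has $0<r<1$. With $y=x+r$, the first-order conditions give
$$h_x^\eta(y)=h_x^\eta(x)=\psi'(r)\in[a-\ell/4,a+\ell/4].$$
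The second-order condition along $(x-s,y+s)$ gives
$$h^\eta_{xx}(y)-h^\eta_{xx}(x)\le4\psi''=-2\ell.$$
The flux terms in (12) cancel. By (9), $M'\le-\ell$ almost everywhere on $\{M>0\}$.

Hence $M(t)=0$ at the stated times. Dividing by $r$ and letting $r\to0$, then $\eta\to0$, gives $v\le a+\ell/4$. Since $|Z|\le\ell/6$, part 1 follows.

For part 2, apply the same argument also to $-h$, with centre $-a$ and flux $-H(-\,\cdot)$. The argument used no monotonicity of $H'$. ∎

**Lemma 7.** *Let $I$ be curved and quiet. If $u_0\equiv a$, then $u$ takes values in $I$ on $[0,T]\times\mathbb T$.*

*Proof.* Let $t_*\le T$ be maximal such that $|v-a|\le\ell/4$ on $[0,t_*]\times\mathbb T$. It suffices to prove that this inequality is strict there, since continuity then forces $t_*=T$.

*Step 1: a one-sided bound on second differences.* If $y\pm j\in I$, then curvedness, (8) and (10) give
$$H(y+j)+H(y-j)-2H(y)=\int_0^{|j|}\big[H'(y+s)-H'(y-s)\big]\,ds\ge\gamma|j|-\gamma\delta. \tag{13}$$
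Indeed, the integrand is at least $\gamma$ for $s\ge\delta/2$, and is always at least $-\gamma$.

Fix $t\le t_*$ and $r>0$. Put $s_0=\max(0,t-2r/\gamma)$. For $s\in[s_0,t]$, define
$$\rho(s)=r-\tfrac\gamma2(t-s),\qquad D(s,x)=h^\eta(s,x+\rho(s))+h^\eta(s,x-\rho(s))-2h^\eta(s,x).$$
The function $D$ is periodic in $x$. Also $D(s_0,\cdot)=0$, because either $\rho(s_0)=0$, or $s_0=0$ and $h_0$ is affine.

At a spatial maximum, $D_x=0$ and $D_{xx}\le0$. The slopes of $h^\eta$ at $x+\rho$, $x-\rho$ and $x$ therefore have the form $y+j$, $y-j$ and $y$. All three lie in $[a-\ell/4,a+\ell/4]$. By (12), (13) and (10),
$$\partial_sD\le\gamma j-(\gamma|j|-\gamma\delta)+4(\Lambda\zeta+1)\le2\gamma\delta.$$
Integrate over $[s_0,t]$, which has length at most $2r/\gamma$, and let $\eta\to0$. We obtain
$$h(t,x+r)+h(t,x-r)-2h(t,x)\le4\delta r. \tag{14}$$

*Step 2: summation over scales.* Let $v_r(x)=r^{-1}\int_x^{x+r}v(t,y)\,dy$. Inequality (14) says that $v_r(x)-v_r(x-r)\le4\delta$. The average of $v_r(x)$ and $v_r(x-r)$ is $v_{2r}(x-r)$. Therefore
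$$\max v_r\le\max v_{2r}+2\delta,\qquad \min v_r\ge\min v_{2r}-2\delta.$$
Since $v_1\equiv a$, it follows that $\|v_{2^{-n}}-a\|\le2n\delta$.

On $[0,t_*]$ we have $v=a-\mathcal D[J-H(a)]$ and $|J-H(a)|\le K^{p+3}$. By (6),
$$\|v(t)-v_{2^{-n}}\|\le CK^{p+3}2^{-n/4}.$$
Choose $n\le C\log K$ so that the right side is at most one. For large $K$,
$$\|v(t)-a\|\le1+\frac{C\ell}{\log K}<\frac\ell4.\qquad∎$$

## 5. Large solutions decrease

**Proposition 8.** *For each $K\ge K_0$ there is an event of probability at least $1-e^{-K^\theta}$ on which the following holds. For every $u_0\in\mathcal X$ with $\|u_0\|\le K$, the solution of (1) exists on $[0,T]$ and*
$$\sup_{0\le t\le T}\|u(t)\|\le1.05K,\qquad \sup_{20\le t\le T}\|u(t)\|\le0.8K. \tag{15}$$
*Under the hypothesis of Theorem 2(c), take $\kappa=0$ and $\varepsilon<\sigma/2$. Then the second bound holds on $[3K^{-\varepsilon/2},T]$.*

*Proof.* It suffices to prove (15) for the flux $H$, since the solution then never reaches the truncation. We prove the upper bounds on $u$ outside an event of probability $\frac12e^{-K^\theta}$. The lower bounds follow by applying this to $-u$, whose flux and noise also satisfy (F) and (N). As before, we may assume (8).

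By Lemma 5, choose deterministic flat or curved intervals
$$I_0\subset[0,0.05K],\quad I_1\subset[0.6K,0.65K],\quad I_2\subset[0.7K,0.75K],\quad I_3\subset[K,1.05K].$$
Also put $I_*=[0.65K,0.7K]$. Work on the event that all five intervals are quiet, which has the required probability by (11).

Let $U_i$ be the solution started from the centre $a_i$ of $I_i$. By Lemmas 6 and 7, $U_i$ takes values in $I_i$. Comparison gives $u\le U_3\le1.05K$.

If $I_*$ is flat, Lemma 6 with $\ell=K/20$ gives $u(t)\le0.7K$ for $t\ge20$, and we are done.

Suppose that $I_*$ is not flat. By (8),
$$H'(y)-H'(x)\ge K^{\kappa+2\varepsilon}-4\omega\ge K^\varepsilon\qquad(0\le x\le0.65K,\ \ y\ge0.7K). \tag{16}$$
Let $\tilde u$ be the solution started from $\max(u_0,a_0)$. Then $\tilde u\ge u$ and $\tilde u\ge U_0\ge0$. Since $u_0$ has mean zero,
$$\int\tilde u(0)\le a_0+\tfrac12\|u_0\|_1\le0.55K.$$
Set
$$f_1=(U_1-\tilde u)_+,\qquad f_2=(\tilde u-U_2)_+.$$
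Conservation of mass gives $\|f_1(t)\|_1\ge0.05K\ge1$.

By Lemma 3, $\partial_tf_i+\partial_x(b_if_i)\le\partial_x^2f_i$, where $b_i$ is the difference quotient of $H$ between $\tilde u$ and $U_i$. Suppose $f_1(t,x)f_2(t,y)>0$. Then $b_1(t,x)$ is an average of $H'$ over a subinterval of $[0,0.65K]$, and $b_2(t,y)$ is an average over a subinterval of $[0.7K,\infty)$. Hence, using (16),
$$b_2(t,y)-b_1(t,x)\ge K^\varepsilon,\qquad \tilde u(t,y)-\tilde u(t,x)\ge0.05K.$$
By uniform continuity of $\tilde u$, all such pairs $x,y$ are at distance at least some $\varrho\in(0,1/2)$ on $\mathbb T$, uniformly in $t\le T$.

Choose a smooth periodic $\phi$ with $0\le\phi\le1$ and $\phi(r)=1-r$ on $[\varrho/2,1-\varrho/2]$. Define
$$Q(t)=\iint\phi(y-x)f_1(t,x)f_2(t,y)\,dx\,dy.$$
Mollify the two differential inequalities in space, apply the product rule, and remove the mollification. In the sense of distributions in time,
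$$Q'\le\iint f_1(x)f_2(y)\Big[(b_2(y)-b_1(x))\phi'(y-x)+2\phi''(y-x)\Big]\,dx\,dy.$$
Where $f_1(x)f_2(y)>0$, we have $\phi'=-1$ and $\phi''=0$. Therefore
$$Q'\le-K^\varepsilon\|f_1\|_1\|f_2\|_1\le-K^\varepsilon Q. \tag{17}$$
This estimate does not depend on $\varrho$.

Let $\tau=K^{-\varepsilon/2}$. Since $Q(0)\le K^2$, we have $Q(\tau)\le K^2e^{-K^{\varepsilon/2}}$. Integrate the first inequality in (17) over $[\tau,2\tau]$. As $\|f_2\|_1$ is nonincreasing and $K^\varepsilon\tau\ge1$,
$$\|f_2(2\tau)\|_1\le K^2e^{-K^{\varepsilon/2}}.$$
Since $\tau\ge L^{-2}$, Lemma 3 gives $\|f_2(t)\|\le CLK^2e^{-K^{\varepsilon/2}}\le1$ for $t\ge3\tau$. At these times,
$$u\le\tilde u\le U_2+1\le0.8K.$$

Finally, under the hypothesis of Theorem 2(c), $A''$ has constant sign near each of $\pm\infty$, so (F) holds with $\kappa=0$. Also $\operatorname{osc}_{I_*}H'\ge cK^\sigma>K^{2\varepsilon}$. Thus only the non-flat case occurs, for both $u$ and $-u$. ∎

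**Proof of Theorem 1(a) in case (R).** Letting $K\to\infty$ excludes blow-up before $T$, and $T$ is arbitrary. Now take $T=20$. Integrating the tail bounds of Proposition 8 over $K\ge\max(K_0,\|u_0\|)$ gives
$$\mathbb E\sup_{t\le20}\|u(t)\|^r\le C_r(1+\|u_0\|^r),\qquad \mathbb E\|u(20)\|^r\le0.8^r\|u_0\|^r+C_r.$$
Iteration with the Markov property yields (2). ∎

## 6. Function-valued noise and arbitrary flux

We prove Theorem 1(a) in case (T) by stochastic Moser iteration, in the manner of Dareiotis and Gerencsér [DG].

We use Lenglart's inequality in the following form [GS]. Let $X,B$ be nonnegative continuous adapted processes, with $B$ nondecreasing and $\mathbb EX_\tau\le\mathbb EB_\tau$ for all stopping times $\tau\le1$. Then
$$\mathbb E\sup_{t\le1}X_t^k\le\frac{k^{-k}}{1-k}\,\mathbb EB_1^k\qquad(0<k<1). \tag{18}$$

*Step 1: an identity without the flux.* On bounded time intervals,
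$$\sum_k|S_sg_k|^2\le S_sG\le Cs^{-d/(2q)}.$$
For $0<2\alpha<1-d/(2q)$, the Gaussian field $\sum_k\int_0^t(t-s)^{-\alpha}S_{t-s}g_k\,dW_s^k$ therefore has bounded variance. It lies almost surely in every space-time $L^m$ with $m<\infty$. The factorisation method [DZ, §5.3] gives (N).

First replace $A$ by a globally Lipschitz truncation. No constant below depends on the flux. Since $\sum\|g_k\|_2^2<\infty$, the solution lies in $L^2_tH^1_x$, and the usual variational Itô formula applies. Localising in $\|u\|$, we obtain for $\Phi\in C^2$
$$d\int\Phi(u)+\int\Phi''(u)|\nabla u|^2\,dt=\frac12\int G\,\Phi''(u)\,dt+dM, \tag{19}$$
where $M$ is a local martingale. The flux term vanishes because $\Phi''(u)A(u)\cdot\nabla u$ is a divergence.

Since $d/(2q)<1$, the Hölder, Gagliardo–Nirenberg and Young inequalities give
$$\int G\varphi^2\le\lambda\|\nabla\varphi\|_2^2+C\lambda^{-C}\|\varphi\|_2^2\qquad(0<\lambda\le1). \tag{20}$$
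Let $Y=(1+u^2)^{1/2}$ and $\Phi(u)=Y^m$, with $m\ge2$. Then $\Phi''\le m^2Y^m$ and $\Phi''|\nabla u|^2\ge2|\nabla Y^{m/2}|^2$. Taking $\lambda=m^{-2}$ in (20) gives
$$d\|Y\|_m^m+\|\nabla Y^{m/2}\|_2^2\,dt\le Cm^C\|Y\|_m^m\,dt+dM. \tag{21}$$

*Step 2: iteration.* Fix $r\ge1$ and set
$$\chi=1+\tfrac2d,\quad m_n=2r\chi^n,\quad t_n=\tfrac12(1-2^{-n}),\quad N_n=\|Y\|_{L^{m_n}([t_n,1]\times\mathbb T^d)}.$$
Let $\psi$ vanish before $t_n$, equal one after $t_{n+1}$, and be affine in between. With $m=m_n$, put
$$X_t=\psi(t)\|Y(t)\|_m^m+\int_0^t\psi\,\|\nabla Y^{m/2}\|_2^2\,ds.$$
By (21) and localisation, the hypothesis of (18) holds with $B_t=C^{n+1}\int_{t_n}^{t\vee t_n}\|Y\|_m^m\,ds$.

The inequality $\|\varphi\|_{2\chi}^{2\chi}\le C\|\varphi\|_{H^1}^2\|\varphi\|_2^{4/d}$ gives $N_{n+1}^{m}\le C\sup_{t\le1}X_t$. Apply (18) with $k=r/m_n=\chi^{-n}/2$:
$$\mathbb EN_{n+1}^r\le\exp\big(C(n+1)\chi^{-n}\big)\,\mathbb EN_n^r.$$
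The product of these factors converges. By (21) and Gronwall's lemma, $\mathbb EN_0^r\le C\|Y(0)\|_{2r}^r$. Fatou's lemma now gives
$$\mathbb E\|u(1)\|^r\le C_r(1+\|u_0\|_{2r}^r). \tag{22}$$

Repeat the argument with $t_n=0$ and $\psi=1$. This time replace $N_n$ by $\max(N_n,\|Y(0)\|)$, add $\|Y(0)\|^m$ to $X$, and add $2\|Y(0)\|^m$ to $B$. The result is
$$\mathbb E\sup_{t\le1}\|u(t)\|^r\le C_r(1+\|u_0\|^r). \tag{23}$$
This bound is uniform in the truncation and can be iterated in time. It excludes blow-up, and both (22) and (23) pass to the original flux.

*Step 3: dissipation.* Take $m=2r$ and $\varphi=|u|^{m/2}\operatorname{sign}u$. Since $\int u=0$,
$$\|\varphi\|_2\le C_m\|\nabla\varphi\|_2.$$
Otherwise a normalised sequence of such $\varphi$ would converge in $L^2$ to the constant $1$ or $-1$. The corresponding functions $u$ would converge in $L^1$ to the same constant, contradicting $\int u=0$.

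Use $\Phi(u)=|u|^m$ in (19), together with (20) and $|u|^{m-2}\le\lambda\varphi^2+C_\lambda$ for small $\lambda$. This gives
$$d\|u\|_m^m\le(C-c\|u\|_m^m)\,dt+dM.$$
Hence $\mathbb E\|u(t)\|_m^m\le e^{-ct}\|u_0\|_m^m+C$. Combining this with (22), (23) and the Markov property proves (2). ∎

## 7. Synchronisation and the invariant measure

**Proof of Theorem 1(b).** We weight the distance by a Lyapunov function, as in the weak Harris theorem of Hairer, Mattingly and Scheutzow.

By (2), there are $T_1\ge1$ and $C_0\ge1$ such that $V_n=\|u(nT_1)\|+\|v(nT_1)\|$ satisfies
$$\mathbb E_nV_{n+1}\le\tfrac12V_n+C_0.$$
Here $\mathbb E_n$ denotes conditioning on the past at time $nT_1$. Let $D_n=\|u(nT_1)-v(nT_1)\|_1$, which is nonincreasing.

Put $R=4(C_0+1)$. On $\{V_n\le R\}$, estimate (2) shows that both solutions stay below a fixed bound during the next unit of time, with conditional probability at least $1/2$. On that event the drift in (7) is bounded by a fixed constant. Lemma 3 therefore gives $\eta\in(0,1)$ with
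$$\mathbb E_nD_{n+1}\le\big(1-\eta\mathbf 1_{\{V_n\le R\}}\big)D_n.$$
For $\lambda=\eta/(2C_0)$, it follows that
$$\mathbb E_n\big[D_{n+1}(1+\lambda V_{n+1})\big]\le D_n\Big(1-\eta\mathbf 1_{\{V_n\le R\}}+\tfrac\lambda2V_n+\lambda C_0\Big).$$
The last factor is at most $1-\eta/2+\lambda V_n/2$ if $V_n\le R$, and at most $1-\lambda+3\lambda V_n/4$ otherwise. In both cases it is at most $\max(1-\lambda,3/4)(1+\lambda V_n)$. Iteration and $L^1$ contraction prove (3).

Now suppose $|A'(u)|\le C(1+|u|)^p$. Put $w=u-v$ and $R_t=1+\sup_{[t,t+1]}(\|u\|+\|v\|)$. By Lemma 3,
$$\|w(t+1)\|\le CR_t^{pd}\|w(t)\|_1\le CR_t^{pd+1/2}\|w(t)\|_1^{1/2}.$$
Cauchy–Schwarz, (2) and (3) give (4) for times at least one. For earlier times it follows from (2). ∎

**Proof of Theorem 1(c).** Write
$$u(t+1)=S_1u(t)-\int_t^{t+1}\operatorname{div}S_{t+1-s}A(u(s))\,ds+\big[z(t+1)-S_1z(t)\big].$$
By (2) and (6), the first two terms are bounded in probability in $C^{1/4}(\mathbb T^d)$, uniformly in $t$. The last term has the law of $z(1)$. Thus the laws of $u(t)$, $t\ge1$, are tight in $\mathcal X$. The Krylov–Bogoliubov theorem gives an invariant measure.

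For any invariant $\mu$, estimate (2) gives
$$\int(\|u\|^r\wedge n)\,d\mu\le\int\Big(C_r(1+e^{-c_rt}\|u\|^r)\wedge n\Big)\,d\mu.$$
Letting $t\to\infty$ and then $n\to\infty$ proves the moment bound.

Integrate (3) against the product of two invariant measures. It follows that they agree on all bounded $L^1$-Lipschitz functions. The $L^1$ and supremum norms generate the same Borel sets on $\mathcal X$, so the two measures coincide. ∎

## 8. Proof of Theorem 2

**(a)** Proposition 8 and invariance give, for $K\ge K_0$,
$$\mu(\|u\|>0.8K)\le\mu(\|u\|>K)+e^{-K^\theta}.$$
Iterating along $K_j=1.25^jK$ yields
$$\mu(\|u\|>0.8K)\le\sum_{j\ge0}e^{-K_j^\theta}\le Ce^{-K^\theta}.$$
This holds for every $\theta\in(0,2(1-\kappa))$, which proves (a).

**(b)** First use the truncated flux $H$, with Lipschitz constant $L=K^{p+1}$. Let $u$ and $v$ start from $u_0,v_0\in\mathcal X$. On $[0,1]$, solve
$$\partial_tw+\partial_x\frac{H(u+(1-t)w)-H(u)}{1-t}=\partial_x^2w,\qquad w(0)=v_0-u_0.$$
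The fraction is $L$-Lipschitz in $w$ and vanishes at $w=0$. Picard iteration therefore gives an adapted, continuous, mean-zero solution, and it satisfies (7) with $|b|\le L$. Use (6) and the singular Gronwall lemma for $t\le L^{-2}$, and Lemma 3 afterwards. This gives
$$\sup_{t\le1}\|w(t)\|\le CL\|u_0-v_0\|.$$

The process $u+(1-t)w$ starts from $v_0$, ends at $u(1)$, and solves the truncated equation with the additional force $-w$. This force amounts to adding the drift $-\langle w,e_k\rangle/\sigma_k$ to each $W^k$. The $\ell^2$ norm of these drifts is at most $CL\|u_0-v_0\|$. By Girsanov's theorem and Pinsker's inequality, the laws of $u(1)$ and $v(1)$ are within $CL\|u_0-v_0\|$ in total variation.

Removing the truncation by means of (2), we obtain for the original equation
$$\|\operatorname{Law}u(1)-\operatorname{Law}v(1)\|_{TV}\le CK^{p+1}\|u_0-v_0\|+\frac{C(1+\|u_0\|+\|v_0\|)}K.$$
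Apply this to the pair of data $(u(t),v(t))$, where $v$ is stationary and driven by the same noise as $u$. Take expectations, use (2) and (4), and choose $K=K_0e^{c't}$ with $c'>0$ small. This proves (5).

**(c)** Let $K_j=1.25^jK$, with $K$ so large that $\sum_{j\ge0}3K_j^{-\varepsilon/2}\le1$. Given $u_0$, choose $n$ with $\|u_0\|\le K_n$.

Apply the last assertion of Proposition 8 successively at the levels $K_n,\dots,K_1$, for a time $3K_j^{-\varepsilon/2}$ at level $K_j$. Then apply it at level $K$ until time one. The Markov property gives
$$\mathbb P(\|u(1)\|>0.8K)\le\sum_{j\ge0}e^{-K_j^\theta}\le Ce^{-K^\theta},$$
uniformly in $u_0$. This proves the moment bounds. Restarting (4) and (5) at time one removes their dependence on the initial data.

**(d)** Picard iteration with the Dirichlet heat kernel gives a unique solution up to blow-up of the supremum norm. For the flux $H$ it gives a global solution $u$. Fix $T\ge20$ and $K\ge\max(K_0,\|u_0\|)$.

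Regard the same white noise as a noise on $\mathbb T$, now including its constant mode. It satisfies (N). By Sections 3 and 4, outside an event of probability $e^{-K^\theta}$ there is a periodic solution $U$ with $K\le U\le1.05K$ up to time $T$.

The difference $w=u-U$ solves (7) in $(0,T)\times(0,1)$. It is nonpositive initially and at most $-K$ at both endpoints. Thus $w_+$ vanishes near the lateral boundary. Integrating the local inequality of Lemma 3 shows that $w_+=0$.

The symmetric argument gives $u\ge-1.05K$. Hence the truncation is not reached before time $T$, with probability at least $1-2e^{-K^\theta}$. Letting $K\to\infty$ completes the proof. ∎
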